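\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Band matrices and periods of symbol curves]{Non-Hermitian band matrices with varying entries and periods of symbol curves}
\author{Claude}
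\date{Autonomous unpublished manuscript}

\begin{abstract}
Rodrigues' descendants of a polynomial are, up to explicit factors, determinants of band matrices whose diagonals are sampled from linear functions. We study band matrices of any width whose diagonals are sampled from complex polynomials of any higher degree. Under explicit conditions, satisfied by almost every symbol, we prove that the eigenvalue-counting measures converge and that the limit is carried by analytic arcs. Its logarithmic potential is piecewise the real part of a period of the symbol curve. This is a Schmidt--Spitzer theorem with variable coefficients. We obtain the same conclusions for non-self-adjoint semiclassical differential operators of any order $N\ge2$ on the circle. The proof replaces the Stokes geometry of higher order equations by a count of transcendence degree.
\end{abstract}

\maketitle

\section{Introduction}

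In 1960 P.~Schmidt and F.~Spitzer \cite{SS} found that the eigenvalues of large Toeplitz band matrices $(a_{j-k})$ need not approach the curve traced by the symbol $a(w)=\sum a_jw^j$, $|w|=1$. They gather instead on finitely many analytic arcs, with a density later computed by I.~I.~Hirschman \cite{Hi}. Seven years earlier M.~Kac, W.~L.~Murdock and G.~Szeg\H o \cite{KMS} had determined the eigenvalue distribution of \emph{Hermitian} matrices whose entries vary slowly along the diagonals. We are concerned with matrices which have varying entries and are not Hermitian.

\subsection{Main problem}
Fix integers $p,q\ge1$ and $N\ge2$, and put $r=p+q$. Let $\cP$ be the complex vector space of \emph{symbols}
\[
a(x,w)=\sum_{j=-p}^{q}a_j(x)w^j=\sum_{k=0}^{N}b_k(w)x^k,\qquad \deg a_j\le N .
\]
With $a_j=0$ for the remaining $j$, set
\[
T_n(a)=\big(a_{j-k}(k/n)\big)_{j,k=0}^{n-1},
\]
and let $\mu_n$ be the root-counting probability measure of $\det(T_n(a)-zI)=\det T_n(a-z)$. \emph{Does $\mu_n$ converge, and is the limit carried by curves?} For this question see \cite{BLM,BS}. To our knowledge it has been open even for $p=q=1$, that is, for three-term recurrences with varying complex coefficients.

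Our starting point is the paper of R.~B\o gvad, Ch.~H\"agg and B.~Shapiro \cite{BHS} on the Rodrigues' descendants $(P^n)^{(m)}$ of a polynomial $P$. The recurrence for the Taylor coefficients of $w\mapsto P(z+w)^n$ gives
\[
(P^n)^{(m)}(z)=(-n)^mP(z)^{n-m}\det\big(a_{j-k}(k/n)\big)_{j,k=0}^{m-1},
\]
where $a(x,w)=xP(z+w)/w-P'(z+w)$. This symbol is linear in $x$. Its zero locus is rational, and the determinant is a single Cauchy integral. In \cite{BHS} the limiting potential is expressed through the heights of the saddle points of that integral; see \cite{HS} for arbitrary $P$. For $N\ge2$ the zero locus of a generic symbol has positive genus, and no explicit integral formula is known. We show that a description of the same kind holds, with periods in place of heights.

\subsection{Main results}
The \emph{symbol curve} of $a$ and its \emph{marked points} are
\[
\Sigma_a=\{(x,w)\in\bC\times\bC^*:a(x,w)=0\},\qquad B^\xi=\Sigma_a\cap\{x=\xi\},
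\]
where $\xi$ always denotes $0$ or $1$. Put $B=B^0\cup B^1$. Let $\beta\in H_1(\Sigma_a,B;\bQ)$ have boundary $\sum n_PP$, where $P=(x_P,w_P)$. We define its \emph{real period}, and a $1$-form on $\Sigma_a$, by
\begin{equation}\label{eq:H}
H_\beta(a)=\Re\int_\beta x\,\frac{\dd w}{w}-\sum_{P\in B}n_Px_P\log|w_P|,
\qquad \omega=\frac{\dd w}{w\,\partial_xa}.
\end{equation}
When $a$ varies, $\beta$ is transported by continuity.

Call $a$ \emph{tame} if $\deg a_{-p}=\deg a_q=N$ and the polynomials $a_{-p}$, $a_q$, $w^pb_N$ have simple roots. The roots $c_1,\dots,c_r\in\bC^*$ of $b_N$ are then called \emph{poles}. The \emph{exponents} of $a$ are the roots of $a_{-p}$, the negatives of the roots of $a_q$, and the numbers
\[
\rho_i=-\frac{b_{N-1}(c_i)}{c_i\,b_N'(c_i)},\qquad i=1,\dots,r .
\]
These $2N+r$ numbers are the residues of $x\,\dd w/w$ at the punctures of $\Sigma_a$, so their sum is zero.

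\begin{definition}
A symbol $a$ is \emph{strongly generic} if:
\begin{enumerate}
\item[(G1)] it is tame, and both polynomials $a_q(x)-a_q(\xi)$ have simple roots;
\item[(G2)] the function $a$ on $\bC\times\bC^*$ and the functions $a(0,\cdot)$, $a(1,\cdot)$ on $\bC^*$ have only non-degenerate critical points, and all the corresponding critical values are pairwise distinct;
\item[(G3)] up to a factor, the only linear relation over $\bQ$ among the imaginary parts of the exponents is that their sum vanishes.
\end{enumerate}
\end{definition}

Almost every symbol is strongly generic, see Lemma~\ref{lem:generic}. Below, $L_\mu$ and $\mathcal C_\mu$ denote the logarithmic potential and the Cauchy transform of a measure $\mu$.

\begin{theorem}\label{th:matrix}
Let $a$ be strongly generic. Then $\mu_n$ converges weakly to a probability measure $\mu_a$ without atoms. Moreover, every point outside a finite set $\cE\subset\bC$ has a neighborhood $D$, containing a finite union $\Gamma$ of real-analytic arcs, with the following properties.

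\noindent{\rm(i)} Any compact subset of $D\setminus\Gamma$ is free of eigenvalues of $T_n(a)$ for large $n$.

\noindent{\rm(ii)} For each component of $D\setminus\Gamma$ there is a class $\beta\in H_1(\Sigma_{a-z},B;\bQ)$ such that, in this component,
\[
L_{\mu_a}(z)=\int_0^1\log|a_{-p}(x)|\,\dd x+H_\beta(a-z),\qquad
\mathcal C_{\mu_a}(z)=\int_\beta\omega .
\]

\noindent{\rm(iii)} On an arc separating components with classes $\beta_+$ and $\beta_-$,
\[
H_{\beta_+-\beta_-}(a-z)=0,\qquad
\dd\mu_a=\frac1{2\pi}\Big|\int_{\beta_+-\beta_-}\omega\Big|\,|\dd z| .
\]
All this holds, with the same $\mu_a$, for $T_n(a^{(n)})$ whenever $a^{(n)}\to a$ in $\cP$.
\end{theorem}

The last assertion covers the other usual sampling rules, such as $a_{j-k}\big(\frac{j+k}{2n}\big)$. The first relation in (iii) is a condition of Boutroux type, imposed on a single period.

The same symbol defines a semiclassical differential operator on $\bR/2\pi\bZ$,
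\[
P_h(a)=\sum_{k=0}^Nb_k(e^{i\theta})\Big(\frac hi\frac{\dd}{\dd\theta}\Big)^k,\qquad h>0 .
\]

\begin{theorem}\label{th:circle}
Let $a$ be strongly generic, and let $b_N$ have no zeros on the unit circle. For small $h$ the spectrum of $P_h(a)$ is discrete. If $z_j(h)$ are the eigenvalues, listed with algebraic multiplicities, then $h\sum_j\delta_{z_j(h)}$ converges vaguely as $h\to0$. The limit has no atoms and equals $\frac1{2\pi}\Delta u$ for a subharmonic function $u\ge0$. Statements {\rm(i)--(iii)} hold for it, with the formulas in {\rm(ii)} replaced by $u(z)=H_\beta(a-z)$, where $\beta\in H_1(\Sigma_{a-z};\bQ)$.
\end{theorem}

\begin{remark}
Computing traces of powers, as in \cite{KMS}, shows that $\mu_a$ has the same harmonic moments as the image of $\dd x\,\dd\theta/2\pi$ on $[0,1]\times[0,2\pi]$ under $a(x,e^{i\theta})$. That image is the answer in the Hermitian case. Unless the Jacobian of this map vanishes identically, the image is absolutely continuous, and hence singular with respect to $\mu_a$.
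\end{remark}

Theorem~\ref{th:matrix} follows from our main technical result, which gives the determinant up to a bounded factor. Regular symbols and walls are defined in \S\ref{sec:curves}. The former make up an open set of full measure in $\cP$, and the latter are real-analytic hypersurfaces $\{H_\beta=0\}$.

\begin{theorem}\label{th:det}
Every regular symbol has a neighborhood $\Omega\subset\cP$, a finite union of walls $\cW\subset\Omega$ and a finite set $\cB\subset H_1(\Sigma_a,B;\bQ)$ with the following property. For each component of $\Omega\setminus\cW$ there is $\beta\in\cB$ such that, uniformly on its compact subsets,
\begin{equation}\label{eq:det}
\log|\det T_n(a)|=nU(a)+O(1),\qquad U(a)=\int_0^1\log|a_{-p}|\,\dd x+H_\beta(a),
\end{equation}
as $n\to\infty$. Furthermore,
\begin{equation}\label{eq:lower}
U(a)\ge\frac qr\int_0^1\log|a_{-p}|\,\dd x+\frac pr\int_0^1\log|a_q|\,\dd x .
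\end{equation}
\end{theorem}

\subsection{Methods}
Both spectral problems lead to the Fuchsian equation
\begin{equation}\label{eq:ode}
\sum_{k=0}^Nb_k(w)\Big(hw\frac{\dd}{\dd w}\Big)^ky=0 ,
\end{equation}
and we need the exponential size of various functions of its monodromy. For $N\ge3$ this is a well-known difficulty, because Stokes lines cross and create new ones \cite{BNR}. We do not use Stokes lines. The argument has three steps.

First we build a finite net of arcs along which the elementary WKB approximation is valid. A contraction on flags selects exact solutions of WKB type at its vertices. They form a non-degenerate solution of a system of algebraic equations, so they are algebraic functions of the monodromy.

Second, we use these solutions to construct, for a basis of cycles $\gamma$ on $\Sigma_a$, algebraic functions $X_\gamma$ of the monodromy with $|X_\gamma|\asymp e^{H_\gamma/h}$. The number of parameters in the monodromy is at most the first Betti number of $\Sigma_a$. Hence every other algebraic function of the monodromy is tied to the $X_\gamma$ by a polynomial relation with constant coefficients, and this relation dictates its size.

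Third, we solve the recurrence behind $T_n(a)$ by Mellin integrals of solutions of \eqref{eq:ode}. We construct saddle point contours for them which are again algebraic over the monodromy.

The paper is arranged as follows. Symbol curves are treated in \S\ref{sec:prelim}, and the first two steps in \S\ref{sec:monodromy}. The third step and the proofs of the theorems occupy \S\ref{sec:proofs}. In \S\ref{sec:final} we list what remains open.

\begin{remark}
Real Jacobi matrices with varying entries were treated in \cite{KVA}; see \cite{LVA} for recent work on longer recurrences. Particular complex families appear in \cite{STT,BS}. For differential operators, concentration on curves is known for Sturm--Liouville problems with polynomial potentials \cite{TS}, and for small analytic perturbations of self-adjoint operators \cite{Ro}. Small random perturbations lead to different limits \cite{BPZ,Sj}.

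Several ideas below are borrowed. The $X_\gamma$ imitate the Voros symbols \cite{Vo}, and the theory of spectral networks \cite{GMN} predicts that monodromy has expansions in such symbols. The growth of monodromy was studied in \cite{Si,KNPS}; our monotone arcs are the non-critical paths of \cite{KNPS}. The count in the second step is an elementary form of Abhyankar's inequality \cite{Ab}. The determinant expansion in \S\ref{sec:det} is modelled on Widom's formula \cite{Wi}, and the monodromy argument in Lemma~\ref{lem:generic} on that of Ilyashenko \cite{Il}.
\end{remark}

\section{Various preliminaries}\label{sec:prelim}

\subsection{Facts from potential theory}\label{sec:potential}
We write $L_\mu(z)=\int\log|z-\zeta|\,\dd\mu(\zeta)$ and $\mathcal C_\mu=2\partial_zL_\mu$. The Riesz measure of a subharmonic function $u$ is $\frac1{2\pi}\Delta u$. It has no atoms if $u$ is bounded below. We use two more standard facts.

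\smallskip
\noindent(P1) Suppose subharmonic functions on $\bC$ are locally uniformly bounded above and converge a.e.\ to a finite limit. Then they converge in $L^1_{loc}$ to a subharmonic function, and their Riesz measures converge vaguely. This follows from the compactness theorem \cite[Theorem 4.1.9]{Ho}.

\smallskip
\noindent(P2) Suppose a subharmonic function equals $H_+$ and $H_-$ on the two sides of an open analytic arc, where $H_\pm$ are harmonic near the arc. Since subharmonic functions belong to $W^{1,1}_{loc}$, we have $H_+=H_-$ on the arc. By Green's formula, the Riesz measure on it is $\frac1{2\pi}|2\partial_z(H_+-H_-)|\,|\dd z|$.

\subsection{Symbol curves and their periods}\label{sec:curves}
Let $a$ be tame and put $\pi(x,w)=w$. A \emph{turning point} is a point $w\in\bC^*$, not a pole, for which $a(\cdot,w)$ has a multiple root. There are finitely many, because $a_q$ has simple roots.

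\begin{definition}
A tame symbol is \emph{regular} if:
\begin{enumerate}
\item[(R1)] the imaginary parts of its exponents are non-zero and pairwise distinct;
\item[(R2)] $a$, $\partial_xa$ and $\partial_wa$ have no common zero in $\bC\times\bC^*$;
\item[(R3)] the roots of $a(0,\cdot)$ and of $a(1,\cdot)$ are simple, and none of them is a pole or a turning point.
\end{enumerate}
\end{definition}

For tame $a$, the closure $\overline\Sigma_a\subset\bC P^1\times\bC P^1$ meets the lines $w=0$, $w=\infty$, $x=\infty$ transversally, in $N$, $N$ and $r$ points respectively. Under (R2) it is a smooth, hence connected, curve of bidegree $(N,r)$ and genus $(N-1)(r-1)$. Therefore
\begin{equation}\label{eq:betti}
d:=\dim H_1(\Sigma_a;\bQ)=2(N-1)(r-1)+2N+r-1=2Nr-r+1 .
\end{equation}
By (R1), $a_{-p}$ and $a_q$ have no real roots, so for regular $a$ each $B^\xi$ has $r$ points. Regularity is an open condition. The pairs $(\Sigma_a,B)$ form a locally trivial family as long as $a$ is tame, (R2) holds and $B$ has $2r$ points. The functions $H_\beta$ are pluriharmonic. When we differentiate \eqref{eq:H}, the boundary terms cancel, and we get
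\begin{equation}\label{eq:derivative}
2\,\partial_zH_\beta(a-z)=\int_\beta\omega .
\end{equation}

We regard $H_1(\Sigma_a;\bQ)$ as a subspace of $H_1(\Sigma_a,B;\bQ)$. Call $\beta$ \emph{balanced} if $\sum_{P\in B^1}n_P=0$, and hence also $\sum_{P\in B^0}n_P=0$. A \emph{wall} in a ball of regular symbols is the zero set of $H_\beta$ for a non-zero balanced class $\beta$.

\begin{lemma}\label{lem:generic}
{\rm(a)} Almost every symbol is strongly generic.

\noindent{\rm(b)} If $a$ is strongly generic, then $a-z$ is regular for all $z$ outside a finite set $\cE$.

\noindent{\rm(c)} If moreover $z_0\notin\cE$ and $\beta\ne0$ is balanced, then $z\mapsto H_\beta(a-z)$ does not vanish identically near $z_0$.
\end{lemma}

In particular, walls are proper real-analytic subsets.

\begin{proof}
(a) Strong genericity consists of countably many semialgebraic conditions, so it suffices to see that each is dense. For (G1) this is clear.

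For (G2), replace $a$ by $a+sx+tw$. By Sard's theorem, for generic $(s,t)$ all the critical points are non-degenerate, and those of $a$ avoid the lines $x=\xi$. The gradient of a critical value with respect to $(s,t)$ is the corresponding critical point $(x,w)$. These points are distinct, so the critical values are generically distinct.

For (G3), fix $b_N$. Then $-b_{N-1}\,\dd w/(b_Nw)$ can be any rational form with at most simple poles at $0,\infty,c_1,\dots,c_r$. Its residues are the $\rho_i$ and the sums of the exponents at $0$ and at $\infty$. The remaining coefficients of $a_{-p}$ and $a_q$ are free. So the exponents can be moved arbitrarily, subject to having sum zero.

(b) Tameness and the exponents of $a-z$ do not depend on $z$, since $p,q\ge1$ and $N\ge2$. Condition (R1) follows from (G3). We exclude the critical values in (G2) and the values $a(\xi,c_i)$. If a root $w$ of $a(\xi,w)=z$ is a turning point of $a-z$, then the discriminant of $x\mapsto a(x,w)-a(\xi,w)$ vanishes. This discriminant is a Laurent polynomial in $w$, and (G1) shows that it is non-zero for large $w$. So only finitely many further $z$ have to be excluded.

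(c) Suppose that $H_\beta(a-z)\equiv0$. Then $\beta$ belongs to the space $\mathcal N$ of classes over which the integral of $\omega$ vanishes identically in $z$. This space is invariant under the monodromy around the critical values in (G2).

By the Picard--Lefschetz formulas \cite{AGV}, a simple loop around one such value $z_*$ adds to $\beta$ a multiple of a vanishing class $\delta$. If $z_*$ is a critical value of $a$, then $\delta$ is the vanishing cycle at a node, and $\int_\delta\omega$ has a non-zero limit as $z\to z_*$. If $z_*$ is a critical value of $a(\xi,\cdot)$, then $\delta$ is the short arc between two merging marked points, and $|\int_\delta\omega|\asymp|z-z_*|^{1/2}$. In both cases $\delta\notin\mathcal N$. So the multiple is zero, and $\beta$ is invariant under all the monodromy.

The monodromy is transitive on each $B^\xi$, so $n_P$ is constant on each $B^\xi$. Since $\beta$ is balanced, it follows that $\partial\beta=0$. By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{De}, every invariant class in $H^1(\overline\Sigma_{a-z};\bQ)$ comes from a smooth compactification of the total space of this family. That is a rational surface, and its $H^1$ vanishes. By Poincar\'e duality, the image of $\beta$ in $H_1(\overline\Sigma_{a-z};\bQ)$ is zero.

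Thus $\beta$ is a rational combination of small loops around the punctures, and $H_\beta$ is $-2\pi$ times the same combination of the imaginary parts of the exponents. By (G3) all the coefficients are equal. This means that $\beta=0$, a contradiction.
\end{proof}

\section{Monodromy and periods of symbol curves}\label{sec:monodromy}

Fix a regular symbol $a_*$. Throughout this section $a$ is close to $a_*$ and $h>0$ is small. The constants $c,C>0$, and those implied by $O(\cdot)$ and $\asymp$, do not depend on $a$ or $h$.

\subsection{The differential equation}\label{sec:ode}
Put $\vartheta=hw\,\dd/\dd w$ and $Y=(y,\vartheta y,\dots,\vartheta^{N-1}y)^T$. Equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:system}
hw\,Y'=A(w)Y,
\end{equation}
where $A(w)$ is the companion matrix of $a(\cdot,w)/b_N(w)$. Its eigenvalues are the roots $x_j(w)$ of $a(\cdot,w)$. Its eigenvectors are the columns $V(w)e_j=(1,x_j,\dots,x_j^{N-1})^T$ of a Vandermonde matrix $V(w)$.

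The matrix $A$ is holomorphic at $0$. So the monodromy $M_0$ around $0$ has the eigenvalues $e^{2\pi ix/h}$, where $x$ runs over the roots of $a_{-p}$. By (R1) they are distinct and different from $1$.

At $c_i$ the matrix $A(w)/w$ has a simple pole, with a residue of rank one and trace $\rho_i\notin\bR$. This singularity is non-resonant. Hence the monodromy $M_i$ around $c_i$ satisfies $\operatorname{rank}(M_i-I)=1$, and the solutions fixed by $M_i$ are holomorphic at $c_i$.

\subsection{Monotone arcs}
Consider a $C^1$ arc $w(s)$, $s_0\le s\le s_1$, in $\bC^*$ which avoids the poles and turning points. Put $\lambda_j(s)=x_j(w(s))\,w'(s)/w(s)$. The arc is \emph{monotone} if the branches can be numbered so that
\begin{equation}\label{eq:order}
\Re\lambda_1(s)>\dots>\Re\lambda_N(s)\qquad\text{for all } s .
\end{equation}
On such an arc we always use this numbering. The arc is \emph{fully monotone} if in addition $\Re(\lambda_j-\xi w'/w)$ never vanishes, for all $j$ and for $\xi=0,1$. Both properties persist under small changes of $a$ and $C^1$-small changes of the arc, and the next two lemmas are uniform under such changes. Put
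\[
R=-V^{-1}\frac{\dd V}{\dd s},\qquad E_j(s)=\exp\int_{s_0}^s\Big(\frac{\lambda_j}h+R_{jj}\Big)\dd s .
\]
The first lemma is classical \cite{Bi}.

\begin{lemma}\label{lem:wkb}
On a monotone arc, \eqref{eq:system} has solutions $\Phi_j=E_jV(e_j+O(h))$, $j=1,\dots,N$.
\end{lemma}

\begin{proof}
The substitution $Y=E_jVu$ gives
\[
u'=h^{-1}\operatorname{diag}(\lambda_i-\lambda_j)\,u+(R-R_{jj}I)u .
\]
Impose $u_j(s_0)=1$, $u_i(s_0)=0$ for $i>j$, and $u_i(s_1)=0$ for $i<j$. Variation of constants gives an integral equation $u=e_j+\mathcal Iu$. By \eqref{eq:order}, for $i\ne j$ the $i$-th component of $\mathcal Iu$ is $O(h\|u\|_\infty)$. The $j$-th component is $O(\max_{i\ne j}\|u_i\|_\infty)$. Hence $\mathcal I^2=O(h)$ and $\mathcal Ie_j=O(h)$, so $u=(1-\mathcal I)^{-1}e_j=e_j+O(h)$.
\end{proof}

\begin{lemma}\label{lem:flags}
For a monotone arc there is $\delta_0>0$ with the following property. Let $\delta\le\delta_0$, and let $Y_i^\pm$ be solutions with $|V^{-1}Y_i^--e_i|\le\delta$ at $s_0$ and $|V^{-1}Y_i^+-e_i|\le\delta$ at $s_1$. Then
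\begin{equation}\label{eq:cap}
\operatorname{span}(Y_1^-,\dots,Y_j^-)\cap\operatorname{span}(Y_j^+,\dots,Y_N^+)
\end{equation}
is a line, spanned by a solution of the form
\[
E_jV\Big(e_j+O\big(h+\delta e^{-c(s-s_0)/h}+\delta e^{-c(s_1-s)/h}\big)\Big).
\]
\end{lemma}

\begin{proof}
The space \eqref{eq:cap} has dimension at least one. Let $\sum t_i\Phi_i$ belong to it. Put $m_i(s)=|t_iE_i(s)/E_j(s)|$ and
\[
m_-=\max_{i>j}m_i(s_0),\qquad m_+=\max_{i<j}m_i(s_1),
\]
where an empty maximum is zero. By \eqref{eq:order},
\[
m_i(s)\le Cm_-e^{-c(s-s_0)/h}\quad(i>j),\qquad m_i(s)\le Cm_+e^{-c(s_1-s)/h}\quad(i<j).
\]
Membership in the first span, read at $s_0$, gives $m_-\le C(\delta+h)(|t_j|+m_+)$. Membership in the second, read at $s_1$, gives $m_+\le C(\delta+h)(|t_j|+m_-)$. So $m_\pm\le C(\delta+h)|t_j|$ for small $\delta$ and $h$. In particular $t_j=0$ forces the solution to vanish, so \eqref{eq:cap} is a line. Taking $t_j=1$ gives the estimate.
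\end{proof}

\subsection{A finite net of arcs}\label{sec:net}
Let $Z\subset\bC P^1$ consist of $0$, $\infty$, the poles, the turning points and $\pi(B)$, all taken for $a_*$.

\begin{lemma}\label{lem:net}
Every finite set $S_0\subset\bC P^1\setminus Z$ is contained in a finite set $S\subset\bC P^1\setminus Z$ such that each $v\in S$ is an interior point of a fully monotone arc $\sigma_v$ with both ends in $S$.
\end{lemma}

\begin{proof}
Full monotonicity means that the real parts of the forms $(x_i-x_j)\,\dd w/w$, $i\ne j$, and $(x_j-\xi)\,\dd w/w$ do not vanish on the tangent vectors of the arc. Outside $Z$ these forms have no zeros.

In a local coordinate $t$ centered at a point of $Z$, each of the forms equals $g\,\dd t/t$, where $g=g_0t^\nu(1+o(1))$ is a convergent Puiseux series and $g_0\ne0$. Either $\nu>0$, or $\nu=0$ and $g_0\notin\bR$. Indeed, at $0$ and $\infty$ the second alternative holds by (R1). At a pole exactly one branch $x_j$ is unbounded, and $x_j\,\dd w/w$ has a simple pole with residue $\rho_i\notin\bR$. All other branches are bounded at the points of $Z\cap\bC^*$.

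Remove small open discs centered at the points of $Z$, leaving a compact set $K\supset S_0$. We claim that each $v\in K$ is an interior point of a fully monotone arc with ends in the interior of $K$. For $v$ in the interior, take a short segment in a generic direction.

For $v\in\partial K$, write $t=t(v)e^{\eta+is}$, so that $K$ is locally $\{\eta\ge0\}$. On a curve $\eta=\eta(s)$ we have
\[
\Re(g\,\dd t/t)=(\eta'\Re g-\Im g)\,\dd s .
\]
Forms with $\Im g(v)\ne0$ impose no restriction on short arcs of small slope. If the discs are small, each remaining form has $\nu>0$, and then $k_g:=\Re(tg'/g)(v)>0$. For such a form we need $\eta'$ to differ from
\[
\Im g/\Re g=k_gs+O(|\eta|+s^2).
\]
Choose $k_\pm>0$ with $k_-<k_g<k_+$ for all these forms. For small $\varepsilon>0$ put $\kappa=k_-\varepsilon/4$ and
\[
\eta(s)=\kappa s+k_\pm s^2/2\qquad\text{for }0\le\pm s\le\varepsilon .
\]
Then $\eta'-\Im g/\Re g\ge\kappa+c|s|-C(\kappa|s|+s^2)>0$, and $\eta(\pm\varepsilon)>0$. This proves the claim.

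A $C^1$-small deformation with fixed ends makes the arc through $v$ pass through any prescribed point near $v$. By compactness, finitely many pairs of ends serve all points of $K$. Let $S$ consist of these ends and $S_0$.
\end{proof}

We now make the following choices for $a_*$.

\smallskip
\noindent(1) Let $P\in B^\xi$, and let $x(w)$ be the branch with $x(w_P)=\xi$. By (R3) it is holomorphic and $x'(w_P)\ne0$. Choose a short monotone segment $\sigma_P$, given by $w_P+s\zeta_P$, $|s|\le1$, along which $\Re\int(x-\xi)\,\dd w/w$ has negative second derivative in $s$. Any small $\zeta_P$ in a generic direction with $\Re(x'(w_P)\zeta_P^2/w_P)<0$ will do. Let $Q_P$ be the initial point of the lift of $\sigma_P$ through $P$.

\smallskip
\noindent(2) Call a path on $\Sigma_{a_*}$ \emph{polygonal} if it projects to a chain of monotone segments with vertices outside $Z$. Near any point outside $Z$ there are two independent monotone directions. Hence every path with ends outside $\pi^{-1}(Z)$ is homotopic to a polygonal one. Fix a base point $Q_0\notin\pi^{-1}(Z)$ and polygonal loops $\gamma_1,\dots,\gamma_d$ which form a basis of $H_1(\Sigma_{a_*};\bQ)$. Fix also polygonal paths from $Q_0$ to each $Q_P$.

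\smallskip
\noindent(3) Apply Lemma~\ref{lem:net}, with $S_0$ consisting of the ends of the $\sigma_P$ and the vertices of the paths in (2).

\smallskip
\noindent(4) Let $W$ be $\bC^*$ with small closed discs around the poles removed. The discs must avoid all the chosen arcs, and also the unit circle if it contains no pole.

\smallskip
Finally, take a ball $\Omega\ni a_*$ and $h_0>0$ so small that the poles stay inside their discs and the estimates below apply on $\Omega\times(0,h_0)$.

\subsection{WKB solutions which are algebraic over the monodromy}
Let $\cO$ be the ring of complex-valued real-analytic functions of $(a,h)\in\Omega\times(0,h_0)$. It is an integral domain; let $\cK$ be its field of fractions. From now on a \emph{solution} at $v\in W$ is an initial value $Y(v)\in\cK^N$. Continuation along a path in $W$ is given by a matrix in $GL_N(\cO)$.

\begin{lemma}\label{lem:count}
In a suitable basis of solutions, the entries of all monodromy matrices lie in a subfield $F\subset\cK$ of transcendence degree at most $d$ over $\bC$.
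\end{lemma}

\begin{proof}
The monodromy group is generated by $M_0,\dots,M_r$. The eigenvalues of $M_0$ are distinct elements of $\cO$, so we may take an eigenbasis. Then $M_0$ involves $N$ elements of $\cK$. Write $M_1-I$ as a column times a row. Rescaling the basis vectors, we make every entry of the column equal to $0$ or $1$. Then $M_1$ involves $N$ further elements. Each remaining matrix $M_i-I$ has rank one and involves at most $2N-1$ elements. By \eqref{eq:betti}, the total is $2N+(r-1)(2N-1)=d$.
\end{proof}

Let $\bF$ be the field of all elements of $\cK$ which are algebraic over $F$. Call a solution \emph{rational} if it is an $\bF$-linear combination of the continuations of this basis. This does not depend on the path of continuation. A line of solutions is rational if it is spanned by a rational solution.

\begin{proposition}\label{prop:frames}
For each $Q=(x_j(v),v)\in\pi^{-1}(S)$ there is a solution $Y_Q$, with $Y_Q(v)\in\cO^N$, which spans a rational line and satisfies
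\begin{equation}\label{eq:frame}
Y_Q=\frac{E_j}{E_j(v)}\,V\big(e_j+O(h)\big)\qquad\text{on all of }\sigma_v .
\end{equation}
Here $E_j(v)$ is the value of $E_j$ at the point $v$ of $\sigma_v$.
\end{proposition}

\begin{proof}
First fix $(a,h)$. Consider collections $\ell=(\ell_Q)$ of lines of solutions, where $\ell_Q$ is spanned at $v$ by $V(v)(e_j+\chi_Q)$. We require that the $j$-th coordinate of $\chi_Q$ is zero and $|\chi_Q|<\delta_0$, where $\delta_0$ serves all the arcs in Lemma~\ref{lem:flags}.

Both ends of $\sigma_v$ lie in $S$, so $\ell$ provides $N$ lines at each of them. Let $\Theta(\ell)_Q$ be the line \eqref{eq:cap} which they determine. The map $\Theta$ is holomorphic in the coordinates $\chi$. Since $v$ is an interior point of $\sigma_v$, Lemma~\ref{lem:flags} shows that its values are $O(h)$. By Cauchy's estimates, $\dd\Theta=O(h)$ for $|\chi|\le\delta_0/2$. So $\Theta$ has a unique fixed point there, with $\chi=O(h)$, and $1-\dd\Theta$ is invertible at it. By the implicit function theorem its coordinates belong to $\cO$.

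Define $Y_Q(v)=V(v)(e_j+\chi_Q)$. A second application of Lemma~\ref{lem:flags}, now with $\delta=O(h)$, gives \eqref{eq:frame}.

It remains to prove rationality. Continue the basis of Lemma~\ref{lem:count} to each point of $S$ along a fixed path, and use these bases as coordinates. Continuation along any path between points of $S$ is then a monodromy matrix. Hence $\Theta$ is a rational self-map of a product of projective spaces, \emph{defined over $F$}. Our fixed point is a $\cK$-point at which $\Theta$ is regular, because the intersections \eqref{eq:cap} are transversal. Also $\det(1-\dd\Theta)\ne0$ there, since at a fixed point this determinant does not depend on the coordinates.

Let $u$ be the coordinates of the fixed point in a standard affine chart containing it. Any derivation $\mathfrak d$ of $F(u)$ over $F$, applied to $u=\Theta(u)$, gives $(1-\dd\Theta)\,\mathfrak du=0$. So $\mathfrak d=0$. In characteristic zero this implies that $F(u)$ is algebraic over $F$.
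\end{proof}

Multiplying the basis of Lemma~\ref{lem:count} by a common element of $\cK^*$ does not change $F$. So we may assume that $Y_{Q_0}$ is itself rational.

\begin{lemma}\label{lem:voros}
Let $\gamma$ be one of the chosen polygonal paths, going from $Q$ to $Q'$. There is $X_\gamma\in\cO$ with
\[
\log|X_\gamma|=\frac1h\Re\int_\gamma x\,\frac{\dd w}w+O(1)
\]
such that $\nu X_\gamma Y_{Q'}$ is rational whenever $\nu\in\cK^*$ and $\nu Y_Q$ is rational. In particular, $X_\gamma\in\bF$ if $\gamma$ is closed.
\end{lemma}

\begin{proof}
By taking products, it suffices to treat one monotone segment from $v$ to $v'$, lifted to its $j$-th branch. Let $Y_i$ and $Y_i'$ be the solutions of Proposition~\ref{prop:frames} over $v$ and $v'$, numbered according to this segment. After continuation along it, write $Y_k=\sum_iY_i'G_{ik}$. By Lemma~\ref{lem:wkb},
\[
G=(I+O(h))\operatorname{diag}\big(E_i(s_1)\big)(I+O(h)).
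\]
By \eqref{eq:order} and the Cauchy--Binet formula, its leading principal minors are $\Delta_k=E_1(s_1)\cdots E_k(s_1)(1+O(h))$. So $X=\Delta_j/\Delta_{j-1}$, where $\Delta_0=1$, belongs to $\cO$ and has the required size.

Choose $\nu_i,\nu_i'\in\cK^*$ such that $\nu_iY_i$ and $\nu_i'Y_i'$ are rational. Then the matrix $(G_{ik}\nu_k/\nu_i')$ has entries in $\bF$. The corresponding ratio of its minors is $X\nu_j/\nu_j'$, which therefore lies in $\bF$. Hence $\nu_jXY_j'$ is rational.
\end{proof}

\subsection{Growth of algebraic functions of the monodromy}

\begin{theorem}\label{th:growth}
Let $f\in\cO\cap\bF$, $f\ne0$. There are a finite union of walls $\cW\subset\Omega$ and a finite set $\cB\subset H_1(\Sigma_a;\bQ)$ with the following property. For each component of $\Omega\setminus\cW$ there is $\beta\in\cB$ such that, uniformly on its compact subsets,
\begin{equation}\label{eq:growth}
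\log|f(a,h)|=H_\beta(a)/h+O(1)\qquad\text{as }h\to0 .
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:count}, the $d+1$ elements $f,X_{\gamma_1},\dots,X_{\gamma_d}$ of $\bF$ are algebraically dependent over $\bC$. So there is a non-trivial identity
\begin{equation}\label{eq:relation}
\sum_kf^k\,\Pi_k(X_{\gamma_1},\dots,X_{\gamma_d})=0,
\end{equation}
where the $\Pi_k$ are polynomials whose coefficients do not depend on $(a,h)$. Dividing by a power of $f$, we may assume that $\Pi_0$ is a non-zero polynomial.

To a monomial $\prod X_{\gamma_i}^{m_i}$ we assign the class $\gamma=\sum m_i\gamma_i$. By Lemma~\ref{lem:voros}, the modulus of this monomial is $\asymp e^{H_\gamma/h}$. Let $\mathcal G$ be the finite set of classes which occur in \eqref{eq:relation}. Let $\cB$ consist of all $(\gamma-\gamma')/(k'-k)$, where $\gamma,\gamma'\in\mathcal G$ and $k\ne k'$ occur in \eqref{eq:relation}. Let $\cW$ be the union of the walls defined by differences of distinct elements of $\mathcal G$ and by differences of distinct elements of $\cB$.

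Take a connected compact set $K\subset\Omega\setminus\cW$. On $K$ each non-zero $\Pi_k$ has a single dominant monomial, with class $\gamma(k)$, say. Hence $|\Pi_k|\asymp e^{H_{\gamma(k)}/h}$ on $K\times(0,h_K)$ for some $h_K>0$. In particular $\Pi_0\ne0$ there, and so $f\ne0$.

At each point of $K\times(0,h_K)$, the two largest terms of \eqref{eq:relation} have comparable moduli. Thus $|h\log|f|-H_\beta(a)|\le Ch$ for some $\beta\in\cB$, which a priori depends on $(a,h)$. But the functions $H_\beta$, $\beta\in\cB$, are uniformly separated on $K$. After decreasing $h_K$, these conditions define finitely many disjoint closed subsets which cover the connected set $K\times(0,h_K)$. So only one $\beta$ occurs. Exhausting a component by connected compact sets completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Solving the recurrence by contour integrals}
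The rows of the infinite matrix $(a_{j-k}(hk))$ give the recurrence
\begin{equation}\label{eq:rec}
\sum_{j=-p}^qa_j\big(h(k-j)\big)\,\psi(k-j)=0,\qquad k\in\bZ .
\end{equation}
Its extreme coefficients never vanish, so a solution is determined by any $r$ consecutive values.

We use homology with coefficients in the solutions of \eqref{eq:system}. A \emph{chain} is a finite sum $\tau=\sum\sigma\otimes Y$, where $\sigma$ is a path in $W$ and $Y$ is a solution continued along $\sigma$. If $\sigma$ goes from $v$ to $v'$, then $\partial(\sigma\otimes Y)=v'\otimes Y-v\otimes Y$. The chain is \emph{rational} if all the $Y$ are rational. With $y$ the first component of $Y$, put
\[
\psi_\tau(k)=\sum\int_\sigma w^{-k}y(w)\,\frac{\dd w}w\in\cK,\qquad k\in\bZ .
\]
If $\partial\tau=0$, integration by parts produces no boundary terms. Then \eqref{eq:ode} shows that $\psi_\tau$ solves \eqref{eq:rec}.

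\begin{lemma}\label{lem:homology}
The sequences $\psi_\tau$, where $\tau$ runs over the rational cycles, form an $\bF$-vector space of dimension at most $r$.
\end{lemma}

\begin{proof}
The sequence $\psi_\tau$ depends only on the homology class of $\tau$. The domain $W$ retracts onto a wedge of simple loops $l_0,\dots,l_r$ around $0,c_1,\dots,c_r$. So a rational cycle is homologous to $\sum l_i\otimes Y_i$, where the $Y_i$ are rational and $\sum(M_i-I)Y_i=0$.

Since $M_0-I$ is invertible, $Y_0$ is determined by $Y_1,\dots,Y_r$. Suppose that $M_iY_i=Y_i$ for all $i\ge1$. Then $Y_0=0$ and each $Y_i$ is holomorphic at $c_i$, so $\psi_\tau=0$ by Cauchy's theorem. These conditions define a subspace of codimension $r$.
\end{proof}

\subsection{Contours through the saddle points}
For $P\in B$, let $\gamma_P$ be the chosen path from $Q_0$ to $Q_P$, continued to $P$ along the same branch.

\begin{proposition}\label{prop:saddle}
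For each $P\in B^\xi$ there is a rational cycle whose sequence $\psi_P$ takes values in $\cO$ and satisfies
\begin{equation}\label{eq:psi}
\psi_P(k)=\Lambda_P\,w_P^{-k}\big(1+O(\sqrt h)\big)\qquad\text{for }|k-\xi/h|\le r .
\end{equation}
Here $\Lambda_P$ does not depend on $k$, and
\begin{equation}\label{eq:Lambda}
|\Lambda_P|\asymp\sqrt h\,\exp\Big(\frac1h\Re\int_{\gamma_P}x\,\frac{\dd w}w\Big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the piece through the saddle point.}
Let the branch through $P$ have number $j$ on $\sigma_P$. Apply Lemma~\ref{lem:flags} to $\sigma_P$, using the solutions of Proposition~\ref{prop:frames} at its ends, so that $Y_j^-=Y_{Q_P}$. The line \eqref{eq:cap} is rational. Let $X$ be the function of Lemma~\ref{lem:voros} for the path from $Q_0$ to $Q_P$; then $XY_j^-$ is rational. By the estimate in Lemma~\ref{lem:flags}, the line has a unique generator of the form
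\[
Y_P=XY_j^-+\sum_{i<j}t_iY_i^-,\qquad t_i\in\cO .
\]
This generator is rational, and $Y_P=XE_jV(e_j+O(h))$.

The saddle point $w_P$ moves with $a$. To estimate the integral, we therefore deform $\sigma_P$, keeping its ends, into
\[
w(s)=w_P(a_*)+s\zeta_P+(1-s^2)\big(w_P(a)-w_P(a_*)\big).
\]
The formula for $Y_P$ holds on this arc too. The phase $\varphi(s)=\int_{w(0)}^{w(s)}(x_j-\xi)\,\dd w/w$ satisfies $\varphi(0)=\varphi'(0)=0$ and $\Re\varphi''\le-c$. For $|k-\xi/h|\le r$ we have
\[
w^{-k}y_P(w)=w_P^{-k}y_P(w_P)\,e^{\varphi(s)/h}\big(1+O(|s|+h)\big).
\]
Laplace's method gives \eqref{eq:psi} for the chain $\tau_0=\sigma_P\otimes Y_P$, with
\[
\Lambda_P=y_P(w_P)\,\frac{w'(0)}{w_P}\sqrt{\frac{2\pi h}{-\varphi''(0)}} .
\]
This number satisfies \eqref{eq:Lambda}.

\emph{Step 2: closing the contour.}
The $0$-chains supported in $S$ have the basis $v\otimes Y_Q$, where $Q\in\pi^{-1}(S)$ and $v=\pi(Q)$. For fixed $(a,h)$ we give them the norm
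\[
\Big\|\sum t_Q\,v\otimes Y_Q\Big\|=\sum|t_Q|\,|v|^{-\xi/h}.
\]
Since $\Re\varphi(\pm1)\le-c$, we have
\begin{equation}\label{eq:ends}
\|\partial\tau_0\|\le Ce^{-c/h}\,|y_P(w_P)|\,|w_P|^{-\xi/h}.
\end{equation}

The arc $\sigma_v$ is fully monotone. So, on the branch of $Q$, the function $\Re\int(x-\xi)\,\dd w/w$ strictly decreases along one of the two halves of $\sigma_v$ issuing from $v$. Call this half $\sigma_Q$, and let $v'\in S$ be its end. Define linear maps by
\[
\mathsf D(v\otimes Y_Q)=\sigma_Q\otimes Y_Q,\qquad \mathsf N(v\otimes Y_Q)=v'\otimes Y_Q .
\]
Then $\partial\mathsf D=\mathsf N-1$. Both maps preserve rationality, because each $Y_Q$ spans a rational line. By \eqref{eq:frame},
\[
\|\mathsf N\|\le Ce^{-c/h},\qquad |\psi_{\mathsf D\alpha}(k)|\le C\|\alpha\|\quad\text{for }|k-\xi/h|\le r .
\]
In particular $1-\mathsf N$ is invertible over $\cO$. Therefore
\[
\tau=\tau_0+\mathsf D(1-\mathsf N)^{-1}\partial\tau_0
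\]
is a rational cycle, and $\psi_\tau$ takes values in $\cO$. By \eqref{eq:ends}, the added chain contributes an exponentially small relative error to \eqref{eq:psi}.
\end{proof}

The $w_P$, $P\in B^\xi$, are distinct. By \eqref{eq:psi} and the Vandermonde determinant, for every $(a,h)$ each of the two families $(\psi_P)_{P\in B^\xi}$ is a basis of solutions of \eqref{eq:rec}. Hence
\begin{equation}\label{eq:C}
\psi_P=\sum_{P'\in B^1}C_{PP'}\,\psi_{P'},\qquad P\in B^0,
\end{equation}
with a matrix $(C_{PP'})\in GL_r(\cO)$. By Lemma~\ref{lem:homology}, the $\psi_{P'}$ are also an $\bF$-basis of the space considered there. Consequently \emph{all the $C_{PP'}$ belong to $\bF$}.

\subsection{Proof of Theorem~\ref{th:det}}\label{sec:det}
Let $h=1/n$. The equations \eqref{eq:rec} with $0\le k<n$ form an $n\times(n+r)$ matrix of rank $n$, with columns numbered $-q,\dots,n+p-1$. Its kernel is spanned by the $\psi_P$, $P\in B^0$. For a set $J$ of $r$ column indices, put $\Psi(J)=\det(\psi_P(k))_{P\in B^0,\,k\in J}$. The maximal minor obtained by deleting the columns $J$ equals $\pm\Psi(J)$ times a factor independent of $J$. We use the sets
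\begin{gather*}
J_0=\{-q,\dots,p-1\},\qquad J_1=\{n-q,\dots,n+p-1\},\\
J=\{-q,\dots,-1\}\cup\{n,\dots,n+p-1\}.
\end{gather*}
Deleting $J$ leaves $T_n(a)$. Deleting $J_0$ or $J_1$ leaves a triangular matrix, with diagonal entries $a_{-p}\big(\frac{k+p}n\big)$ or $a_q\big(\frac{k-q}n\big)$ respectively. Comparing sums with integrals, we get
\begin{equation}\label{eq:ratios}
|\det T_n(a)|\asymp e^{n\int_0^1\log|a_{-p}|}\,\Big|\frac{\Psi(J)}{\Psi(J_0)}\Big|,\qquad
\Big|\frac{\Psi(J_1)}{\Psi(J_0)}\Big|\asymp e^{n\int_0^1\log|a_q/a_{-p}|}.
\end{equation}

Put $\widetilde C_{PP'}=C_{PP'}\Lambda_{P'}w_{P'}^{-n}/\Lambda_P$. Expand $\Psi(J)$ by Laplace's rule according to the two parts of $J$. In the second part use \eqref{eq:C} and the Cauchy--Binet formula. By \eqref{eq:psi} we obtain
\begin{equation}\label{eq:widom}
\frac{\Psi(J)}{\Psi(J_0)}=\sum_{\substack{I\subset B^0,\ I'\subset B^1\\ |I|=|I'|=p}}\kappa_{II'}\det\widetilde C_{II'} .
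\end{equation}
Up to a sign and a factor $1+O(\sqrt h)$, the number $\kappa_{II'}$ is a product of two Vandermonde determinants in the $w_P$, divided by a third and multiplied by fixed powers of the $w_P$. So $|\kappa_{II'}|\asymp1$.

Put $\gamma(I,I')=\sum_{P'\in I'}\gamma_{P'}-\sum_{P\in I}\gamma_P$. This is a relative cycle with boundary $\sum_{I'}P'-\sum_IP$. By \eqref{eq:Lambda} and \eqref{eq:H},
\[
|\det\widetilde C_{II'}|\asymp|\det C_{II'}|\,e^{nH_{\gamma(I,I')}(a)} .
\]
The minors $\det C_{II'}$ lie in $\cO\cap\bF$, and they are not all zero. Apply Theorem~\ref{th:growth} to the non-zero ones. Off finitely many walls, each non-zero term of \eqref{eq:widom} then has modulus $\asymp e^{nH_{\beta(I,I')}}$. Here $\beta(I,I')$ is $\gamma(I,I')$ plus a closed class taken from a finite set.

For different pairs $(I,I')$ these classes have different boundaries, so their differences are non-zero. The differences are also balanced. Add the finitely many walls which they define. In each component of the complement, one term of \eqref{eq:widom} dominates the others exponentially. Together with \eqref{eq:ratios} this proves \eqref{eq:det}.

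Finally, comparison of singular values shows that the largest $p\times p$ minor of $\widetilde C$ has modulus at least $c\,|\det\widetilde C|^{p/r}$. Since $|\det\widetilde C|\asymp|\Psi(J_1)/\Psi(J_0)|$, the second relation in \eqref{eq:ratios} gives \eqref{eq:lower}. \qed

\subsection{Proof of Theorem~\ref{th:matrix}}
Let $\cE$ be as in Lemma~\ref{lem:generic}, and let $z_0\notin\cE$. Apply Theorem~\ref{th:det} at $a-z_0$, and put $\Gamma=\{z\in D:a-z\in\cW\}$ for a small disc $D\ni z_0$. By Lemma~\ref{lem:generic}(c), $\Gamma$ is the union of the zero sets of finitely many harmonic functions, none of which vanishes identically. For small $D$ it is therefore a finite union of analytic arcs.

Let $a^{(n)}\to a$, and put $u_n(z)=\frac1n\log|\det T_n(a^{(n)}-z)|$. This is the logarithmic potential of the eigenvalue-counting measure. By \eqref{eq:det}, $u_n(z)\to U(a-z)$ locally uniformly in $D\setminus\Gamma$, which proves (i).

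Letting $z_0$ vary, we see that $u_n$ converges a.e.\ in $\bC$. The matrices have uniformly bounded norms, so their eigenvalues lie in a fixed disc. By (P1), the counting measures converge weakly to a probability measure $\mu_a$, and $L_{\mu_a}(z)=U(a-z)$ in each $D\setminus\Gamma$. With \eqref{eq:derivative} this gives (ii), and (P2) gives (iii). The right-hand side of \eqref{eq:lower} does not depend on $z$. So $L_{\mu_a}$ is bounded below, and $\mu_a$ has no atoms. \qed

\subsection{Proof of Theorem~\ref{th:circle}}
With $w=e^{i\theta}$, the equation $P_h(a)y=0$ is \eqref{eq:ode}. Let $M(a,h)$ be its monodromy along the unit circle. The spectrum of $P_h(a)$ is the zero set of the entire function $z\mapsto\det(I-M(a-z,h))$. If this function is not identically zero, the orders of its zeros are the algebraic multiplicities \cite[Chapter I]{Na}. By Gronwall's inequality, the subharmonic functions
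\[
u_h(z)=h\log|\det(I-M(a-z,h))|
\]
are locally uniformly bounded above.

Take $a_*=a-z_0$ with $z_0\notin\cE$, and write
\[
\det(I-M)=\sum_{k=0}^N(-1)^kf_k,\qquad f_k=\operatorname{tr}{\textstyle\bigwedge^k}M\in\cO\cap\bF .
\]
By Theorem~\ref{th:growth}, in each component of the complement of finitely many walls, every non-zero $f_k$ satisfies $|f_k|\asymp e^{H_{\beta_k}/h}$. We may take $\beta_0=0$.

Substituting $x+it$ for $x$ in the symbol, with $t$ real and small, multiplies the solutions by $w^{-it/h}$. It therefore multiplies $f_k$ by $e^{2\pi kt/h}$ and increases $H_{\beta_k}$ by $2\pi kt$. So the classes $\beta_k$ are pairwise distinct. After adding the walls defined by their differences, we obtain
\[
h\log|\det(I-M)|=\max_kH_{\beta_k}+O(h)
\]
locally uniformly off the walls. The maximum is non-negative, and in each component it is attained by a single class. In particular the determinant is not identically zero in $z$ for small $h$. The proof now ends as that of Theorem~\ref{th:matrix}, using Lemma~\ref{lem:generic}(c), (P1) and (P2). \qed

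\section{Final remarks and open problems}\label{sec:final}

\noindent{\bf 1.} We have not settled the problem for every symbol. Symbols with real coefficients violate (G3), and the symbols of Rodrigues' descendants are not covered either. What Theorem~\ref{th:det} gives without any restriction, through the plurisubharmonic form of (P1), is the convergence of $\frac1n\log|\det T_n(a)|$ in $L^1_{loc}(\cP)$. Is every subsequential limit of $\mu_n$ carried by curves, for every polynomial symbol?

\smallskip
\noindent{\bf 2.} The support of $\mu_a$ is a locally finite union of arcs outside the finite set $\cE$, which carries no mass. We have not excluded that arcs accumulate at $\cE$. We expect that they do not.

\smallskip
\noindent{\bf 3.} The proof restricts the class $\beta$ to a finite list, but does not single it out. It would be interesting to find a geometric rule for it, like the notion of a maximally relevant saddle point in \cite{BHS}. The picture in \cite{GMN} suggests that $\beta$ is always an integral class, whereas we have proved only that it is rational.

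\smallskip
\noindent{\bf 4.} The global inputs to Theorem~\ref{th:growth} are the net of Lemma~\ref{lem:net} and the count in Lemma~\ref{lem:count}. We expect both to have analogues at irregular singular points, with Stokes data added to the monodromy. This would bring in other Newton polygons, as well as operators with polynomial coefficients on the real line.

\end{document}
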